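\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\ks}{\kappa_{\sigma}}
\newcommand{\mn}{\mu_{\min}}
\newcommand{\mx}{\mu_{\max}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Subadditivity over non-uniruled bases]{Subadditivity of Kodaira dimensions over non-uniruled bases in positive characteristic}
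\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:X\to Y$ be a separable fibration of smooth projective varieties in characteristic $p>0$, with $Y$ not uniruled. We prove that if the generic fiber has pseudo-effective canonical divisor, then $K_X-cf^*K_Y$ is pseudo-effective for some $c>0$. The geometric generic fiber may have any singularities. When $Y$ is moreover of general type, we deduce subadditivity of numerical Kodaira dimensions. We also deduce Iitaka's inequality if the canonical divisor of the generic fiber is abundant, and hence always in relative dimension at most two. The results hold for pairs, in every dimension and every positive characteristic.

\emph{Keywords}: Kodaira dimension; positive characteristic; singular fibers; uniruledness.

\emph{MSC}: 14D06; 14E30; 14G17.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a normal projective variety over a field and $D$ a $\QQ$-Cartier $\QQ$-divisor on $X$. We write $\kappa(X,D)$ for the Iitaka dimension of $D$. Nakayama's \emph{numerical dimension} $\ks(X,D)$ is the largest integer $\nu\geq 0$ such that
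$$\limsup_{m\to\infty}\,h^0(X,mD+H)/m^{\nu}>0$$
for some Cartier divisor $H$, and is $-\infty$ if there is no such integer (\cite{Na}). Here $m$ runs over the multiples of the Cartier index. We call $D$ \emph{abundant} if $\kappa=\kappa(X,D)\geq0$ and $h^0(X,mD+H)=O(m^{\kappa})$ for every $H$. Big divisors and semi-ample divisors are abundant, and so is the log canonical divisor of a pair with a good minimal model.

A \emph{fibration} is a projective morphism $f:X\to Y$ with $f_*\OO_X=\OO_Y$. Its generic and geometric generic fibers are $X_\eta$ and $X_{\bar\eta}$. It is \emph{separable} if $k(X)/k(Y)$ is separable, and then $\kappa(X_\eta,D_\eta)=\kappa(X_{\bar\eta},D_{\bar\eta})$. Throughout, $k$ is an algebraically closed field of characteristic $p>0$.

In characteristic zero, proofs of Iitaka's subadditivity conjecture have recently appeared (\cite{OAI}, \cite{FX}). Its direct analogue in characteristic $p$ reads as follows.

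\begin{Conjecture}[{\cite[Conjecture 1.4]{Zh1}}]\label{conj}
For a fibration $f:X\to Y$ of smooth projective varieties over $k$, of dimensions $n$ and $d$,
$$C_{n,d}:\quad \kappa(X)\geq\kappa(Y)+\kappa(X_{\eta},K_{X_{\eta}}).$$
\end{Conjecture}

The generic fiber is regular, but $X_{\bar\eta}$ may be very singular. Cascini, Ejiri, Koll\'ar and Zhang \cite{CEKZ} used this to show that the conjecture is false without further hypotheses. Positive results include the following.
\begin{itemize}
\item[(i)] For smooth $X_{\bar\eta}$, it holds in relative dimension one (\cite{CZ}) and for threefolds with $p>5$ (\cite{EZ}).
\item[(ii)] The inequality for $\ks$ holds if $X_{\bar\eta}$ is smooth with nef canonical divisor (Ejiri \cite{Ej}, who also allows mild $F$-singularities).
\item[(iii)] For $f$ separable and $Y$ of general type, it holds if $X_{\bar\eta}$ has non-nilpotent Hasse--Witt matrix, or is non-uniruled with big canonical divisor (Patakfalvi \cite{Pa1}, \cite{Pa2}).
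\item[(iv)] For threefolds with $p>5$ and arbitrary singular fibers, Zhang proved it when $Y$ has maximal Albanese dimension (\cite{Zh2}). He also proved it when $f$ is separable, $K_{X_\eta}$ is big, and $Y$ is non-uniruled of general type (\cite[Corollary 1.9]{Zh1}).
\end{itemize}

The last result comes from the main theorem of \cite{Zh1}, Theorem 1.5 there. That theorem gives $\kappa(X,D)\geq\dim Y+\kappa(X_\eta,D_\eta)$ for a separable fibration and a Cartier divisor $D$. Besides a condition on the index of $K_X+\Delta$, it has two hypotheses. The divisor $D-K_{X/Y}-\Delta-f^*A$ must be nef and $f$-semi-ample for some big $A$, and the space $S^0_{\Delta_{\bar\eta}}(X_{\bar\eta},D_{\bar\eta})$ of Frobenius stable sections must be non-zero. The second hypothesis often fails when $D_\eta$ is not big (\cite[Section 5.3]{Zh1}). Even in the big case it is arranged there by passing to a minimal model, which confines the applications to threefolds.

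We show that over a non-uniruled base one needs neither Frobenius stable sections nor semi-ampleness.

\begin{Theorem}\label{main}
Let $f:X\to Y$ be a separable fibration over $k$ from a normal projective variety to a smooth projective variety which is not uniruled. Let $D$ be a $\QQ$-Cartier $\QQ$-divisor and $\Delta$ an effective $\QQ$-divisor on $X$. Let $A$ be a big $\QQ$-divisor on $Y$ with $A-K_Y$ pseudo-effective. Assume that

(1) $K_X+\Delta$ is $\QQ$-Cartier and $(X_\eta,\Delta_\eta)$ is strongly $F$-regular;

(2) $D-K_{X/Y}-\Delta-f^*A$ is nef.

\noindent Then
$$\ks(X,D)\geq\dim Y+\ks(X_\eta,D_\eta).$$
If $D_\eta$ is abundant, then also
$$\kappa(X,D)\geq\dim Y+\kappa(X_\eta,D_\eta).$$
If $A-K_Y$ is big, both statements hold for inseparable fibrations as well.
\end{Theorem}

\begin{Remark}
Condition (1) concerns $X_\eta$, not $X_{\bar\eta}$. It is automatic if $X$ is smooth and $\Delta$ has simple normal crossing support and coefficients less than one. Theorem \ref{main} does not contain every case of \cite[Theorem 1.5]{Zh1}. In the presence of Frobenius stable sections, that theorem allows uniruled bases, any big $A$, worse singularities of $X_\eta$ and non-abundant $D_\eta$.
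\end{Remark}

For $A=K_Y$ we obtain the following.

\begin{Corollary}\label{cor}
Let $(X,\Delta)$ be a projective klt pair over $k$ with a log resolution, for instance a smooth variety with $\Delta=0$, or any klt pair of dimension three. Let $f:X\to Y$ be a separable fibration onto a smooth projective non-uniruled variety of general type. Then
$$\ks(X,K_X+\Delta)\geq\kappa(Y)+\ks(X_\eta,K_{X_\eta}+\Delta_\eta).$$
The inequality
$$\kappa(X,K_X+\Delta)\geq\kappa(Y)+\kappa(X_\eta,K_{X_\eta}+\Delta_\eta)$$
holds in each of the following cases:

(1) $K_{X_\eta}+\Delta_\eta$ is abundant;

(2) $\dim X-\dim Y\leq2$.
\end{Corollary}

Already for threefolds, this removes from \cite[Corollary 1.9]{Zh1} the condition $p>5$ and all conditions on the fibers.

\medskip
\textbf{Strategy of the proof.}
With singular fibers, $K_{X/Y}$ need not be pseudo-effective: in Raynaud's example with $p=3$ it is the pullback of a divisor of negative degree (\cite[Example 1.14]{Zh1}). We show that a definite fraction of $K_Y$ always survives in $K_X$.

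\begin{Theorem}\label{pos}
Let $f:X\to Y$ be a fibration over $k$ from a normal projective variety to a smooth projective variety which is not uniruled. Let $\Delta\geq0$ satisfy condition (1) of Theorem \ref{main}. There is a rational number $c\in[0,1)$, positive if $f$ is separable, with the following property. If $D-K_X-\Delta$ is nef and $D_\eta$ is pseudo-effective, then
$$D-cf^*K_Y\ \text{ is pseudo-effective.}$$
\end{Theorem}

We test $D$ against a polarization on a birational model of $X$. The main step is to find a field $\K$ between $k(Y)$ and $k(X)$, depending on the polarization, over which Frobenius pushforward preserves positivity (Proposition \ref{push}). This serves as a substitute for Miyaoka's generic semipositivity theorem. The field is generated by Harder--Narasimhan flags. Such flags are rigid, so bend-and-break controls $\K$ as well as it controls $Y$. We can then use the trace of the \emph{absolute} Frobenius, which sees only the singularities of $X_\eta$. The term $cf^*K_Y$ comes from inserting relative Jacobians into the trace. Their zeros on $X_\eta$ do not depend on $D$, so neither does $c$. This uniformity lets us treat fibers on which $D$ is not big.

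\begin{Remark}
Several ingredients go back to earlier work. The combination of foliations with bend-and-break is due to Miyaoka and Shepherd-Barron \cite{SB}; see also \cite{La2}. Descent of Harder--Narasimhan filtrations through the second fundamental form is from \cite{MR}. The self-improving inequalities in Sections \ref{end} and \ref{sub} follow Viehweg \cite{Vi}, Popa--Schnell \cite{PS} and Ejiri \cite{Ej}. Carrying along one fixed ample linear system is Siu's device \cite{Siu}. Proposition \ref{test} is a characteristic $p$ form of the refined Fujita approximation proposed by Li \cite{Li}; for the complex case see Trusiani \cite{Tr}.
\end{Remark}

\section{Preliminaries}

All hypotheses and conclusions above are unaffected by enlarging $k$, so we assume that $k$ is uncountable. A \emph{model} of a finitely generated field over $k$ is a normal projective variety with that function field. We write $F$ for the absolute Frobenius, $q=p^e$, $n=\dim X$ and $d=\dim Y$. We assume $d\geq1$, the case $d=0$ being trivial.

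\subsection{Base loci}
Let $X$ be a normal projective variety over $k$ and $v$ a divisorial valuation of $k(X)$. For a big $\QQ$-Cartier divisor $L$ put $\sigma_v(L)=\inf\{v(L'):0\leq L'\sim_\QQ L\}$. This function is homogeneous and subadditive, and it vanishes on ample divisors. For Cartier $L$ it equals $\lim v(|jL|)/j$, where $v(|\cdot|)$ is the order of the base ideal.

\begin{Lemma}\label{unif}
There are a very ample divisor $H_1$ and an ideal $\mathfrak c\subseteq\OO_X$, trivial on the smooth locus, such that for every big Cartier divisor $L$ and every $v$,
$$|L+H_1|\neq\emptyset\qquad\text{and}\qquad v(|L+H_1|)\leq\sigma_v(L)+v(\mathfrak c).$$
\end{Lemma}

\begin{proof}
Take $H_1=pH'$ with $H'$ so ample that
$$\mathcal Hom(F_*\OO_X(H_1),\OO_X(H_1))\cong\mathcal Hom(F_*\OO_X,\OO_X)\otimes\OO_X((p-1)H')$$
is generated by global sections $\psi_1,\dots,\psi_N$. On the smooth locus, $\Psi=(\psi_i)$ is a locally split injection. So there the natural map $\varepsilon:F^*F_*\OO_X(H_1)\to\OO_X(H_1)$ factors locally through $F^*\Psi$. Let $\mathfrak c$ be the ideal of functions $x$ such that $x\varepsilon$ factors locally through $F^*\Psi$. In local trivializations, $\mathfrak c\,u\subseteq(\psi_1(u)^p,\dots,\psi_N(u)^p)$ for all $u$.

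Hence, for any Cartier divisor $L'$ and any non-zero $u\in H^0(pL'+H_1)$, some $\psi_i(u)\in H^0(L'+H_1)$ has order at most $(v(u)+v(\mathfrak c))/p$. Apply this $e$ times to a section of $p^eL+H_1$ of order at most $p^e\sigma_v(L)+o(p^e)$, and let $e\to\infty$.
\end{proof}

In particular $|L+2H_1|\neq\emptyset$ for every pseudo-effective Cartier divisor $L$. Therefore
\begin{equation}\label{mono}
\ks(X,D)\geq\ks(X,D')\quad\text{if $jD-D'$ is pseudo-effective for some $j>0$.}
\end{equation}

\subsection{Testing pseudo-effectivity}
Let $\Delta\geq0$ with $K_X+\Delta$ $\QQ$-Cartier. For a birational morphism $\pi:X'\to X$ from a model, write
$$K_{X'}+\Delta_{X'}=\pi^*(K_X+\Delta)+R_{X'},$$
where $\Delta_{X'}$ and $R_{X'}$ are effective without common components. By \cite{BDPP} (see \cite[Theorem 2.22]{FL} for characteristic $p$), a divisor which is not pseudo-effective has negative degree on a covering family of curves. We need to know that $R_{X'}$ does not spoil this.

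\begin{Proposition}\label{test}
If a $\QQ$-Cartier divisor $G$ on $X$ is not pseudo-effective, then there are $\pi:X'\to X$ and an ample divisor $P$ on $X'$ with $(\pi^*G+R_{X'})\cdot P^{n-1}<0$.
\end{Proposition}

\begin{proof}
On every model the volume is a $C^1$ function on the big cone (\cite{BFJ}; \cite{Cu} over any field). Since $\vol(H_1+tG)$ vanishes for large $t$, there is a big Cartier divisor $L$ with $\delta(G)<0$. Here, for a $\QQ$-Cartier divisor $\Xi$ on any model over $X$, we put
$$\delta(\Xi)=\frac1n\frac{d}{dt}\Big|_{t=0}\vol(L+t\Xi).$$

Let $\pi_m:X_m\to X$ be the normalized blow-up of the base ideal of $|mL+H_1|$, and let $N_m$ be the fixed divisor on $X_m$. The divisor $P_m=\pi_m^*(mL+2H_1)-N_m$ is ample and base point free. By Fujita approximation, $(P_m/m)^n\to\vol(L)$ (\cite[Section 3]{LM}). For $|t|\leq1$, Siu's inequality (\cite[Corollary 3.4]{BFJ}, \cite{Cu}) gives
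$$\vol(L+2H_1/m+t\Xi)\geq(P_m/m)^n+nt\,\Xi\cdot(P_m/m)^{n-1}-Ct^2$$
with $C$ independent of $m$. Letting $m\to\infty$ and then $t\to0$ from both sides, we get
\begin{equation}\label{conv}
\Xi\cdot(P_m/m)^{n-1}\longrightarrow\delta(\Xi).
\end{equation}
So it suffices to bound all the $R_{X_m}$ by a single effective Cartier divisor $\Xi$ with $\delta(\Xi)=0$.

Let $v$ be a component of $R_{X_m}$, with coefficient $a$. For $e\gg0$ the sheaf $F^e_*\omega_{X_m}\otimes\OO((n+1)P_m)$ is globally generated, by Serre vanishing and Castelnuovo--Mumford regularity. It surjects onto $\omega_{X_m}((n+1)P_m)$ at smooth points. Hence some $\Theta'\in|K_{X_m}+(n+1)P_m|$ does not contain $v$. The divisor $\Theta'+\Delta_{X_m}-R_{X_m}+(n+1)N_m$ is the pullback of an effective divisor
$$\Theta\sim_\QQ K_X+\Delta+(n+1)(mL+2H_1),$$
and $v(\Theta)=(n+1)v(N_m)-a$. Fix an ample Cartier divisor $H_2$ such that $H_2-K_X-\Delta-2(n+1)H_1$ is ample. For $j\gg0$, subadditivity gives
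$$v(\Theta)\geq\sigma_v((n+1)mL+H_2)\geq(n+1)m\,\sigma_v(L)-\sigma_v(jL-H_2).$$
Together with Lemma \ref{unif}, this yields
$$a\leq(n+1)v(\mathfrak c)+v(|jL-H_2|).$$
Let $\Xi$ be the Cartier divisor defined, on a suitable model, by the product of $\mathfrak c^{n+1}$ and the base ideal of $|jL-H_2|$. Then $R_{X_m}\cdot P_m^{n-1}\leq\Xi\cdot P_m^{n-1}$ for all $m$.

It remains to choose $j$. Put $L_\epsilon=L-\epsilon(H_1+H_2)$. The finite set of prime divisors $w\subset X$ with $\sigma_w(L_\epsilon)>0$ shrinks as $\epsilon$ decreases. Choose $j$ so that it is constant for rational $\epsilon\in(0,1/j]$. By Lemma \ref{unif}, this set contains all components of the pushforward $\Xi_X$ of $\Xi$ to $X$.

Suppose $M\sim_\QQ L_\epsilon$ and $M\geq-t\Xi_X$ for some $t>0$. For small $s>0$, the divisor $(1-s)M_0+sM$ is effective for every effective $M_0\sim_\QQ L_\epsilon$. So its coefficient along a component $w$ of $\Xi_X$ is at least $\sigma_w(L_\epsilon)$. Letting $w(M_0)$ tend to $\sigma_w(L_\epsilon)$, we find that $M\geq0$. Thus $\vol(L_\epsilon+t\Xi)=\vol(L_\epsilon)$ for $t>0$. The derivative of the volume in the direction $\Xi$ therefore vanishes at $L_\epsilon$, and by continuity $\delta(\Xi)=0$.
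\end{proof}

\subsection{Slopes}\label{slopes}
Fix a model $X'$ of $k(X)$ and an ample divisor $P$ on it. Each prime divisor $w\subset X'$ defines a valuation on the perfect closure $k(X)^{\rm perf}$, with valuation ring $\OO_w$. In this subsection and the next, a \emph{field} is a subfield $\K\subset k(X)^{\rm perf}$ finitely generated over $k$.

The \emph{places} of $\K$ are the rings $\OO_w\cap\K$ other than $\K$. They are divisorial valuation rings, and all but finitely many are local rings of any given model. So every model of $\K$ is dominated by an \emph{adapted} one, that is, one having all places among its local rings.

A \emph{bundle} over $\K$ is a finite-dimensional $\K$-vector space with a lattice at each place, coming from a torsion-free coherent sheaf on an adapted model. A \emph{morphism} is a linear map sending lattices into lattices. We call it surjective if it is so on vector spaces. Subspaces and quotients carry the induced lattices. Tensor operations, extension of scalars, $F^*$ and $F_*$ are those of sheaves. So is the restriction of scalars $\Res$ along a finite purely inseparable extension. The degree of a bundle $E$ is
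$$\deg E=\sum_w(P^{n-1}\cdot w)\,w(s),$$
where $0\neq s\in\det E$ and $w(s)$ is measured against the lattice at $\OO_w\cap\K$. It does not change under extension of scalars.

We always take Harder--Narasimhan (HN) filtrations after extending scalars to $k(X)^{\rm perf}$. We write $\mn$ and $\mx$ for the extreme slopes, with $\mn(0)=+\infty$. These are the strong HN filtrations of the corresponding sheaves on $X'$ or its Frobenius covers. They exist, and tensor products of strongly semistable sheaves are strongly semistable, by \cite{RR} and \cite[Theorems 2.7 and 6.1]{La1}. To apply these results, pull back to a generically \'etale smooth alteration \cite{dJ}: nef polarizations are allowed in \cite{La1}, and HN filtrations commute with finite separable extensions. We use the following consequences freely.
\begin{itemize}
\item $\mn$ does not decrease under a surjective morphism, and a lower bound for $\mn$ passes to extensions.
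\item If there is a non-zero morphism $E\to E'$, then $\mn(E)\leq\mx(E')$.
\item $\mn(E\otimes E')\geq\mn(E)+\mn(E')$ and $\mx(\Sym^jE)\leq j\mx(E)$.
\item $F^*$ multiplies all slopes by $p$.
\end{itemize}

\subsection{Differentials}
The differentials over $k$ of the places of $\K$ make $\Omega_\K$ a bundle, with determinant $\omega_\K$. For $\K\subseteq\K'$ we regard $\Omega_{\K'/\K}$ as a quotient bundle of $\Omega_{\K'}$. We call the extension \emph{positive} if $\mn(\Omega_{\K'/\K})\geq0$. By the exact sequence of differentials, a tower of positive extensions is positive.

For a bundle $E$ over $\K'$, let $\mathcal P^j_{\K'/\K}(E)=(\K'\otimes_\K E)/I^{j+1}(\K'\otimes_\K E)$ be the bundle of principal parts. Here $I$ is the ideal of the diagonal, and each lattice is generated by $1\otimes(\text{lattice of }E)$.

\begin{Lemma}\label{jets}
Let $E$ be a bundle over $\K'$.

(1) If $\K'/\K$ is positive, then $\mn(\mathcal P^j_{\K'/\K}(E))\geq\mn(E)$. If it is also finite and purely inseparable, then $\mn(\Res E)\geq\mn(E)$.

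(2) If $\mn(\Omega_{\K'})\geq-\epsilon$ with $\epsilon\geq0$, then $\mn(F^e_*E)\geq\mn(E)/q-n\epsilon$.
\end{Lemma}

\begin{proof}
The $i$-th graded piece of the $I$-adic filtration receives a surjective morphism from $\Omega_{\K'/\K}^{\otimes i}\otimes E$. In the finite purely inseparable case, $I$ is nilpotent and $\K'\otimes_\K\Res E=\mathcal P^j_{\K'/\K}(E)$ for $j\gg0$. This gives (1). For (2), apply the same filtration to the extension $\K'^{1/q}/\K'$, for which $I^{nq}=0$. Transporting $E$ and $\Omega_{\K'}$ to $\K'^{1/q}$ divides their slopes by $q$.
\end{proof}

\begin{Lemma}\label{sff}
Let $E$ be a bundle over $\K$, and let $S\subset E\otimes\K'$ be a subspace with quotient $Q$. Let $x_{ij}\in\K'$ be affine coordinates of $S$ in the Grassmannian, relative to a basis of $E$. Then there is a morphism $S\otimes Q^*\to\Omega_{\K'/\K}$ whose image is spanned by the $dx_{ij}$.
\end{Lemma}

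\begin{proof}
The connection $1\otimes d$ on $E\otimes\K'$ preserves lattices. Its second fundamental form $S\to Q\otimes\Omega_{\K'/\K}$ has matrix $(dx_{ij})$.
\end{proof}

\begin{Lemma}\label{height}
Let $0\neq N\subseteq\Omega_\K$ be spanned by exact forms, with $\mn(N)\geq0$. Then $\K'=\K(x^{1/p}:dx\in N)$ is a positive extension of $\K$, and
$$\deg\omega_{\K'}=\deg\omega_\K-(1-1/p)\deg N.$$
\end{Lemma}

\begin{proof}
The field $\K'^p$ is the field of constants of the $p$-closed foliation $N^\perp$. By \cite{Ek}, in codimension one we have $\Omega_{\K'^p/\K^p}\otimes\K\cong N$ and $\omega_{\K'^p}\otimes\K\cong\omega_\K\otimes(\det N^\perp)^{1-p}$. Now take $p$-th roots, which divides all slopes by $p$, and use $\deg N^\perp=\deg N-\deg\omega_\K$.
\end{proof}

\subsection{Trace maps and Jacobians}\label{trace}
Let $f:X\to Y$ be a fibration with $X$ normal and $Y$ smooth, both projective. Let $\Delta\geq0$ satisfy condition (1) of Theorem \ref{main}, and put $r=n-d$. Fix non-zero rational top forms $\theta$ on $X$ and $\theta_Y$ on $Y$. Canonical divisors will be the divisors of these forms, and sheaves $\OO(G)$ will be subsheaves of $k(X)$.

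With $\mathcal C$ the Cartier operator, put $\Tr_q(u)=\mathcal C^e(u\theta)/\theta$ for $u\in k(X)$. Also define
$$J(u_0,\dots,u_r)=\sum_i(-1)^iu_i\,du_0\wedge\dots\wedge\widehat{du_i}\wedge\dots\wedge du_r\wedge f^*\theta_Y\big/\theta .$$
In each variable, $J$ is a $k(Y)$-linear differential operator of order at most one, and $J(uu_0,\dots,uu_r)=u^{r+1}J(u_0,\dots,u_r)$. For an integral divisor $G$ on a model $X''$ over $X$, a check in codimension one shows that we get maps
\begin{align}
\Tr_q&:F^e_*\OO(qG-(q-1)K_{X''})\to\OO(G),\label{trmap}\\
J&:\OO(G)^{r+1}\to\OO((r+1)G+K_{X''}-f^*K_Y).\label{jmap}
\end{align}

Choose a very ample divisor $H$ and $J_0\in k(X)^*$ such that $J_0\theta$ comes from a section of $(\bigwedge^n\Omega_X)((r+1)H)$ on $X_\eta$. If $f$ is separable, we can and do take $J_0=J(a_0,\dots,a_r)$ with $a_i\in H^0(X,H)$. The divisor
$$B=(\dv J_0+(r+1)H+K_X+\Delta)|_{X_\eta}$$
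is effective and $\QQ$-Cartier. Put $b=1/(p^a-1)$ and $\Gamma=\Delta_\eta+bB$. We fix $a$ so large that $(r+1)b<1$, the pair $(X_\eta,\Gamma)$ is strongly $F$-regular, and the index of $K_{X_\eta}+\Gamma$ is prime to $p$. The last condition holds for $a\gg0$ because $1+b=p^ab$. Choose $e_0>0$ such that $(p^{e_0}-1)(K_{X_\eta}+\Gamma)$ is Cartier. Whenever $\Tr_q$ is used below, $q$ is a power of $p^{e_0}$.

Let $\mathcal B$ be the kernel of the surjection $F^{e_0}_*\OO((1-p^{e_0})(K_{X_\eta}+\Gamma))\to\OO_{X_\eta}$. By Fujita vanishing \cite{Ke}, there is a multiple $H_0=jH$, $j\geq2$, such that
$$H^1\big(X_\eta,\mathcal B\otimes\OO(H_0+(q-1)(H_0-K_{X_\eta}-\Gamma))\big)=0$$
for all $q$, including $q=1$. By induction on $q$,
\begin{equation}\label{onto}
\Tr_q:H^0(X_\eta,qH_0-(q-1)(K_{X_\eta}+\Gamma))\to V_0:=H^0(X_\eta,H_0)\quad\text{is onto.}
\end{equation}
Let $W$ be the $k(Y)$-span of the elements $J_0u^{r+1}$ with $u\in H^0(X,H_0-H)$. If $f$ is separable, these elements are the values $J(ua_0,\dots,ua_r)$, and $ua_i\in V_0$. None of these choices involves $D$.

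\begin{Lemma}\label{regen}
Let $D$ be a $\QQ$-divisor with $D_\eta\geq0$ and $M=D-K_X-\Delta$ nef. Let $m>0$ be such that $mD$ and $mM$ are Cartier. Suppose that $q$ is large, and that $q_1,q_2,t\geq0$ are integers with
\begin{equation}\label{expo}
q_1+(r+1)q_2+t=q,\qquad tm=q-1+q_2,\qquad q_2\leq b(q-1).
\end{equation}
Then $\Tr_q(U_q)\supseteq V_0$, where $U_q$ is the $k(Y)$-span of the products in
$$V_0^{q_1}\cdot W^{q_2}\cdot H^0(X,t(mM+H_0)).$$
\end{Lemma}

\begin{proof}
The divisor $mM+H_0$ is ample, and $t\to\infty$ with $q$. So the last factor spans $H^0(X_\eta,t(mM+H_0))$. For a base point free subspace $V\subseteq H^0(X_\eta,L)$, the Koszul complex shows that $V\otimes H^0(N)\to H^0(N+L)$ is onto as soon as $H^i(N-iL)=0$ for $i>0$. By Fujita vanishing this holds when $N$ is $t(mM+H_0)$ plus a nef divisor, and $L$ is $H_0$ or $(r+1)(H_0-H)$. Multiplying by one factor at a time, we get
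\begin{align*}
U_q&=J_0^{q_2}\,H^0(X_\eta,qH_0+tmM-(r+1)q_2H)\\
&=H^0(X_\eta,qH_0+tmD-(q-1)(K_X+\Delta)-q_2B).
\end{align*}
Since $D_\eta\geq0$ and $q_2\leq b(q-1)$, this space contains the source of \eqref{onto}.
\end{proof}

\section{Proof of Theorem \ref{pos}}

In Sections \ref{field}--\ref{frob} we fix $(X',P)$ as in Section \ref{slopes}, and we assume that $Y$ is not uniruled.

\subsection{An intermediate field}\label{field}
Consider towers
$$k(Y)=\K_0\subseteq\K_1\subseteq\dots\subseteq\K_l\subseteq k(X)$$
of the following kind. For each $i<l$ there are a bundle $E_i$ over $\K_i$ and a subspace $S_i\subset E_i\otimes\K_{i+1}$, with quotient $Q_i$, such that the Grassmann coordinates of $S_i$ generate $\K_{i+1}$ over $\K_i$ and
\begin{equation}\label{gap}
\mn(S_i\otimes Q_i^*)>0.
\end{equation}
Ascending chains of fields between $k(Y)$ and $k(X)$ stabilize. So we can fix a tower whose last field $\K=\K_l$ is maximal.

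\begin{Lemma}\label{adm}
The extension $\K/k(Y)$ is positive. If $E$ is a bundle over a finite purely inseparable extension of $\K$, then its HN filtration is defined over $\K^{\rm perf}$.
\end{Lemma}

\begin{proof}
Each step of the tower is positive, by Lemma \ref{sff} and \eqref{gap}. Let $S$ be a member of the HN filtration of $E$. For $e\gg0$, the bundle $F^{e*}E$ comes from a bundle over $\K$, and $F^{e*}S$ has its coordinates in $k(X)$. This subspace satisfies \eqref{gap}. By maximality its coordinates lie in $\K$.
\end{proof}

\subsection{Bend-and-break}

\begin{Proposition}\label{rigid}
Every finite purely inseparable extension $\K'$ of $\K$ satisfies $\deg\omega_{\K'}\geq0$.
\end{Proposition}

\begin{proof}
Working upwards from $Y$, choose adapted models
$$Z'\to Z_l\to\dots\to Z_0\to Y$$
of $\K',\K_l,\dots,\K_0$ with two properties. The bundle $E_i$ comes from a locally free sheaf $\mathcal E_i$ on $Z_i$. The subspace $S_i$ defines a morphism $Z_{i+1}\to\Gr(\mathcal E_i)$ over $Z_i$, which is then birational onto its image. Let $\mathcal S_i$ and $\mathcal Q_i$ be the tautological sheaves.

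Let $\nu:\tilde Z\to Z'$ be a model on which $\nu^*\Omega_{Z'}/\text{torsion}$ is locally free and the Jacobian ideal $\mathfrak j=\mathrm{Fitt}_{\dim Z'}(\Omega_{Z'})$ becomes invertible. Put
$$\mathcal D=\det(\nu^*\Omega_{Z'}/\text{torsion})\otimes(\mathfrak j\OO_{\tilde Z})^{-1}.$$
The places of $\K'$ are smooth points of $Z'$, so $\mathcal D$ defines the bundle $\omega_{\K'}$. Suppose that a smooth projective curve maps to $\tilde Z$, and that its image in $Z'$ meets the smooth locus. Then the degree of $\mathcal D$ on it equals the degree of the pullback of $\Omega_{Z'}$, with the length of the torsion included.

Assume that $\deg\omega_{\K'}<0$. By \eqref{gap}, the locally free sheaf
$$\mathcal A=\mathcal D^{-1}\oplus\bigoplus_i\mathcal S_i\otimes\mathcal Q_i^*$$
on $\tilde Z$ then has $\mn(\mathcal A)>0$.

\medskip
\textbf{Step 1:} We find a curve through a very general point of $\tilde Z$ on which $\mathcal A$ is ample.

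Let $s$ be the rank of $\mathcal A$, and let $\mathbb P\to\tilde Z$ be the bundle of lines in $\mathcal A^{\oplus s}$. Choose a line bundle $\mathcal L$ on $\tilde Z$ with $\OO_{\mathbb P}(1)\otimes\mathcal L$ ample. If $\OO_{\mathbb P}(1)$ were pseudo-effective, then $\OO_{\mathbb P}(j)\otimes\mathcal L$ would be big for all $j>0$. So $\Sym^{ij}((\mathcal A^*)^{\oplus s})\otimes\mathcal L^i$ would have a non-zero section for some $i>0$, which gives $\deg\mathcal L\geq j\mn(\mathcal A)$. This is impossible for large $j$.

Hence $\OO_{\mathbb P}(-1)$ has positive degree on a covering family of curves. Let $C$ be the normalization of a very general member. Its image meets the open set of bases in $\mathbb P$, so the tautological map $\OO_{\mathbb P}(-1)^{\oplus s}|_C\to\mathcal A|_C$ is generically an isomorphism. Thus $\mathcal A|_C$ is ample.

\medskip
\textbf{Step 2:} We deform this curve.

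Let $\gamma:C\to Z'$ be the induced map, and let $x\in C$ be a point with very general image. By \cite[Theorem I.2.16]{Ko},
\begin{align*}
\dim_{[\gamma]}\mathrm{Hom}(C,Z')&\geq\dim\mathrm{Hom}(\gamma^*\Omega_{Z'},\OO_C)-\dim\mathrm{Ext}^1(\gamma^*\Omega_{Z'},\OO_C)\\
&=-\deg\mathcal D|_C+(1-g(C))\dim Z'.
\end{align*}
Composing $\gamma$ with a high power of the Frobenius of $C$ makes the right-hand side as large as we wish, and keeps $\mathcal A|_C$ ample. So there is a non-constant irreducible family of maps $\gamma_t$, containing $\gamma$, with $\gamma_t(x)=\gamma(x)$.

No rational curve passes through the image of $x$ in $Y$. By Mori's bend-and-break lemma (\cite[II.5]{Ko}), the induced maps $C\to Y$ do not depend on $t$. The same then holds for the maps to $Z_0$. Suppose it holds for the maps to $Z_i$. The maps to $\Gr(\mathcal E_i)$ then form a family of sections of a fixed Grassmann bundle over $C$. At $\gamma$, the tangent space to the space of sections is $H^0(C,\mathcal S_i^*\otimes\mathcal Q_i)$. It vanishes because $\mathcal A|_C$ is ample. So this family is constant, and therefore so is the family of maps to $Z_{i+1}$.

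By induction, the maps to $Z_l$ do not depend on $t$. Since $Z'\to Z_l$ is quasi-finite near $\gamma(x)$, neither do the $\gamma_t$. This is a contradiction.
\end{proof}

\subsection{Frobenius pushforward}\label{frob}
The bundle $\Omega_\K$ may have negative slopes. We can nearly remove them by a positive extension.

\begin{Lemma}\label{almost}
For every $\epsilon>0$ there is a positive finite purely inseparable extension $\K'/\K$ with $\mn(\Omega_{\K'})\geq-\epsilon$.
\end{Lemma}

\begin{proof}
By Proposition \ref{rigid}, the degrees $\deg\omega_{\K'}$ of the positive finite purely inseparable extensions of $\K$ have a finite infimum. Choose such a $\K'$ whose degree is within $\delta=\epsilon/(2np^n)$ of the infimum. By Lemma \ref{height},
\begin{equation}\label{small}
\mn(N)\leq2\delta\quad\text{for every non-zero $N\subseteq\Omega_{\K'}$ spanned by exact forms.}
\end{equation}

Let $\mu_1>\dots>\mu_h$ be the HN slopes of $\Omega_{\K'}$. We may assume $\mu_h<0$. Since $\deg\omega_{\K'}\geq0$, we have $\mu_1>0$ and $\mu_h\geq-n\mu_1$. Let $i$ be the first index with $p\mu_{i+1}<\mu_i$. Then
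$$\mu_i\geq\mu_1/p^n>0\qquad\text{and}\qquad p(\mu_i-\mu_{i+1})\geq\mu_i.$$
Let $S$ be the member of the HN filtration with slopes $\mu_1,\dots,\mu_i$, and let $Q$ be the quotient. By Lemma \ref{adm}, there is a least $e\geq0$ such that $S$ is defined over $\K'^{1/p^e}$. We show that $\mu_i\leq2\delta$.

Suppose that $e>0$. The bundle $F^{e*}\Omega_{\K'}$ comes from a bundle over $\K'^p$. The coordinates of its subspace $F^{e*}S$ lie in $\K'$, but not all of them lie in $\K'^p$. Lemma \ref{sff} therefore gives a non-zero morphism
$$F^{e*}(S\otimes Q^*)\to\Omega_{\K'/\K'^p}=\Omega_{\K'}$$
whose image $N$ is spanned by exact forms. We have $\mn(N)\geq p^e(\mu_i-\mu_{i+1})\geq\mu_i$, so \eqref{small} gives the bound.

Suppose that $e=0$. Consider the space of derivations $Q^*\subset\Omega_{\K'}^*$, with quotient $S^*$. The Lie bracket defines a morphism $Q^*\otimes Q^*\to S^*$, which vanishes since $-2\mu_{i+1}>-\mu_i$. The $p$-th power then defines a morphism $F^*Q^*\to S^*$, which vanishes since $-p\mu_{i+1}>-\mu_i$. So $Q^*$ is a $p$-closed foliation. By Jacobson's correspondence, its annihilator $S$ is spanned by exact forms. Now apply \eqref{small} to $N=S$.

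In both cases $\mu_h\geq-np^n\mu_i\geq-\epsilon$.
\end{proof}

\begin{Proposition}\label{push}
For every bundle $E$ over $\K$ and every $q=p^e$,
$$\mn(F^e_*E)\geq\frac{\mn(E)-\deg\omega_\K}{q}.$$
\end{Proposition}

\begin{proof}
Take $\K'$ as in Lemma \ref{almost}, and put $E'=E\otimes\omega_\K^{-1}\otimes\omega_{\K'}$, a bundle over $\K'$. The Grothendieck trace $\Res\omega_{\K'}\to\omega_\K$ gives a surjective morphism $\Res(F^e_*E')\to F^e_*E$. By Lemma \ref{jets} and Proposition \ref{rigid},
$$\mn(F^e_*E)\geq\mn(F^e_*E')\geq\frac{\mn(E')}{q}-n\epsilon\geq\frac{\mn(E)-\deg\omega_\K}{q}-n\epsilon .$$
Let $\epsilon\to0$.
\end{proof}

\subsection{End of the proof}\label{end}
We use the notation of Section \ref{trace}. Put $b'=b$ if $f$ is separable and $b'=0$ otherwise, and set $c=b'/(1+b')$.

Since $c$ does not depend on $D$, it suffices to treat $D+\epsilon H$ for all rational $\epsilon>0$. So we may assume that $D_\eta$ is big. After changing $D$ in its $\QQ$-linear equivalence class, we have $D_\eta\geq0$. Put $M=D-K_X-\Delta$. By Proposition \ref{test}, it is enough to prove
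\begin{equation}\label{goal}
(\pi^*D+R_{X'})\cdot P^{n-1}\geq c\beta,\qquad\text{where }\beta=\pi^*f^*K_Y\cdot P^{n-1},
\end{equation}
for every model $\pi:X'\to X$ and every ample $P$ on $X'$.

Fix $(X',P)$, and let $\K$ be the field of Section \ref{field}. Choose an adapted model $Z$ of $\K$ over $Y$, and a model $\rho:X''\to X$ dominating $X'$ with a morphism $g:X''\to Z$. Let $m$ be such that $mD$ and $mM$ are Cartier and $(r+1)b+(1+b)/m<1$. Define the integral divisor
\begin{equation}\label{G}
G=m(\rho^*D+R_{X''})+\rho^*H_0=m(K_{X''}+\Delta_{X''})+\rho^*(mM+H_0).
\end{equation}
For a divisor $G'$ on $X''$, let $E(G')$ be the bundle over $\K$ given by $g_*\OO(G')$. Since $D_\eta\geq0$, we have $V_0\subseteq E(G)$. Put
$$\lambda=\sup\{\mn(V):\ V\text{ is a $\K$-subspace with }V_0\subseteq V\subseteq E(G)\}.$$
For each such $V$, evaluation is a non-zero morphism from $V\otimes k(X)$ to the rank one bundle defined by $G$. Hence $\lambda$ is finite, and
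\begin{equation}\label{upper}
\lambda\leq\big(m(\pi^*D+R_{X'})+\pi^*H_0\big)\cdot P^{n-1}.
\end{equation}

Fix one such $V$. We define a subspace $W'$ with
$$W\subseteq W'\subseteq E((r+1)G+K_{X''}-\rho^*f^*K_Y).$$
If $f$ is inseparable, let $W'$ be the $\K$-span of $W$. The second inclusion holds because K\"ahler forms pull back to regular forms. If $f$ is separable, let $W'$ be the $\K$-span of $J(V,\dots,V)$. By \eqref{jmap}, the operator $J$ induces a surjective morphism $\mathcal P^1_{\K/k(Y)}(V)^{\otimes(r+1)}\to W'$. So Lemmas \ref{adm} and \ref{jets} give
\begin{equation}\label{jac}
\mn(W')\geq(r+1)\mn(V)\qquad\text{if $f$ is separable.}
\end{equation}

For large $q$, choose $q_1,q_2,t$ satisfying \eqref{expo} with $q_2=b'q+O(1)$. Then $t=(1+b')q/m+O(1)$, and $q_1\geq0$ by the choice of $m$. Consider the bundle
$$U=V^{\otimes q_1}\otimes(W'\otimes\OO(K_Y))^{\otimes q_2}\otimes_kH^0(X,t(mM+H_0)),$$
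where $\OO(K_Y)$ is pulled back to $Z$ and has degree $\beta$. We have
\begin{equation}\label{U}
\mn(U)\geq q\Big(\Big(1-\frac{1+b'}m\Big)\mn(V)+b'\beta\Big)-O(1).
\end{equation}
This follows from \eqref{jac} in the separable case, and from the boundedness of $q_2$ in the other.

By \eqref{G}, $\rho^*(mM+H_0)\leq G-mK_{X''}$. So by \eqref{expo}, multiplication defines a morphism $U\to E(qG-(q-1)K_{X''})$. Its image contains the space $U_q$ of Lemma \ref{regen}. Composing with \eqref{trmap}, we get a morphism
$$F^e_*U\to E(G)$$
whose image contains $V_0$. Therefore $\lambda\geq\mn(F^e_*U)$.

Apply Proposition \ref{push} and \eqref{U}, let $q\to\infty$, and then take the supremum over $V$. The result is
$$\lambda\geq\Big(1-\frac{1+b'}m\Big)\lambda+b'\beta,\qquad\text{that is,}\qquad\lambda\geq mc\beta.$$
Combine this with \eqref{upper}, divide by $m$ and let $m\to\infty$. As $H_0$ does not depend on $m$, we obtain \eqref{goal}. \qed

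\section{Subadditivity of Kodaira dimensions}\label{sub}

We need two lemmas to pass from pseudo-effectivity to sections. Neither uses separability, or that $Y$ is non-uniruled.

\begin{Lemma}\label{ps}
In the setting of Section \ref{trace}, let $D-K_X-\Delta$ be nef and let $A_0$ be very ample on $Y$. Then
$$\ks(X,D+(d+2)f^*A_0)\geq d+\ks(X_\eta,D_\eta).$$
\end{Lemma}

\begin{proof}
Let $H'$ be an ample Cartier divisor on $X$. Let $m\geq2$ be such that $mD$ and $m(K_X+\Delta)$ are Cartier, and let $0\neq u\in H^0(X_\eta,mD+H')$. Lemma \ref{regen} applies to $D_u=D+(H'+\dv u)/m$. Put $G=mD_u+H_0$. Let $\ell\geq0$ be the least integer such that the $k(Y)$-span of $H^0(X,G+\ell f^*A_0)$ contains $V_0$. Also fix $\ell_0$ such that the span of $H^0(X,(r+1)G+K_X+\ell_0f^*A_0)$ contains $W$.

Take $q_1,q_2,t$ as in \eqref{expo} with $q_2<m$. As in Section \ref{end}, multiplying global sections and applying $\Tr_q$ gives a map
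$$F^e_*\OO_Y(-(q_1\ell+q_2\ell_0)A_0)^{\oplus N}\to f_*\OO_X(G)$$
whose image contains $V_0$ at $\eta$. Here $q_1/q\to1-1/m$. Let $\ell'$ be an integer with $\ell'>(1-1/m)\ell+d$. For large $q$, the source twisted by $\ell'A_0$ is globally generated, by Serre vanishing and Castelnuovo--Mumford regularity. So $\ell\leq(1-1/m)\ell+d+1$, that is, $\ell\leq m(d+1)$.

Thus the $k(Y)$-span of $H^0(X,m(D+(d+1)f^*A_0)+H'+H_0)$ contains $uV_0$ for every $u$. Its dimension is therefore at least $h^0(X_\eta,mD+H')$. It follows that
$$h^0(X,m(D+(d+2)f^*A_0)+H'+H_0)\geq h^0(X_\eta,mD+H')\cdot h^0(Y,mA_0),$$
which proves the lemma.
\end{proof}

The next lemma is in the spirit of \cite[Chapter V]{Na}. We give a proof that needs no resolution of singularities.

\begin{Lemma}\label{ab}
Let $f:X\to Y$ be a fibration of normal projective varieties over $k$. Let $D$ be pseudo-effective with $D_\eta$ abundant, and let $A$ be a big $\QQ$-Cartier divisor on $Y$. Then
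$$\kappa(X,D+f^*A)\geq d+\kappa(X_\eta,D_\eta).$$
\end{Lemma}

\begin{proof}
Write $\kappa=\kappa(X_\eta,D_\eta)$. After scaling, we may assume that $D$ is Cartier with $D_\eta\geq0$. We may also assume that, for some ample $A_1$, the ratios of sections of $D+f^*A_1$ generate a field of transcendence degree $\kappa$ over $k(Y)$ which contains $k(Y)$. Passing to a higher model of $X$ preserves the hypotheses. So the Stein factorization of the map given by these sections is a fibration $h:X\to Z$ with $\dim Z=d+\kappa$. Moreover $D+f^*A_1-h^*A_Z$ is linearly equivalent to an effective divisor, for some ample $A_Z$. The field $T=k(Z)$ is algebraically closed in $k(X)$, and it contains every $H^0(X_\eta,mD)$.

By Lemma \ref{unif}, there is a Cartier divisor $H'$ with $H^0(X,mD+H')\neq0$ for all $m>0$. The $T$-spans of the spaces $H^0(X_\eta,mD+H')$ in $k(X)$ increase with $m$. If the span for $m_0$ has dimension $N$, then
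$$h^0(X_\eta,(m+m_0)D+H')\geq N\,h^0(X_\eta,mD)\quad\text{for all }m.$$
By abundance, $N$ is bounded. So the spans stabilize from some $m_0$ on. Let $e_1,\dots,e_N$ be a basis of the stable span. For $0\neq u\in H^0(X,mD+H')$, write $u=\sum t_ie_i$ with $t_i\in T$. We bound the poles of the $t_i$.

Choose a dense open $Z^0\subseteq Z$ over which $D$ has no $h$-vertical component, and over which the $e_i$ are part of a basis of $h_*\OO_X(m_0D+H')$. Over $Z^0$ we have $D\geq0$, and $u$ is a section of $m_0D+H'$. So the $t_i$ are regular on $Z^0$.

Let $w$ be one of the finitely many prime divisors of $X$ outside $h^{-1}(Z^0)$. Its restriction to $T$ is a divisorial valuation. Let $\hat T$ be the completion, which is separable over $T$ by excellence. Since $T$ is algebraically closed in $k(X)$, the ring $\hat T\otimes_Tk(X)$ is a domain. The residue field extension has transcendence degree $n-\dim Z$. So the image of this domain in the $w$-adic completion of $k(X)$ has full transcendence degree over $\hat T$, and the map to the completion is injective. Hence $w$ defines a norm on $\bigoplus\hat Te_i$. All norms on this space are equivalent, so $w(t_i)\geq w(u)-C$ with $C$ independent of $m$ and $u$.

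Consequently there is a Cartier divisor $B_Z$ on $Z$, independent of $m$, such that every $t_i$ is a section of $mD+h^*B_Z$. Some $t_i$ is non-zero. Now write
\begin{align*}
D+f^*A={}&(1-\epsilon)\Big(D+\frac1mh^*B_Z\Big)+\epsilon(D+f^*A_1-h^*A_Z)\\
&+f^*(A-\epsilon A_1)+h^*\Big(\epsilon A_Z-\frac{1-\epsilon}mB_Z\Big).
\end{align*}
Take $\epsilon>0$ small and rational, and then $m$ large. The first three terms are $\QQ$-linearly equivalent to effective divisors, and the last is the pullback of an ample divisor. So $\kappa(X,D+f^*A)\geq\dim Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $D_\eta$ is pseudo-effective. Put $D_0=D-f^*(A-K_Y)$, so that $D_0-K_X-\Delta$ is nef by (2). By Theorem \ref{pos},
$$D-f^*A'\ \text{ is pseudo-effective, where }\ A'=cA+(1-c)(A-K_Y).$$
The divisor $A'$ is big if $f$ is separable, since then $c>0$. It is also big if $A-K_Y$ is big.

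Let $A_0$ be very ample on $Y$. For $j\gg0$ the divisor $jD-(D_0+(d+2)f^*A_0)$ is pseudo-effective. The first inequality now follows from \eqref{mono} and Lemma \ref{ps}, applied to $D_0$. The second follows from Lemma \ref{ab}, applied to $D-f^*A'$ and $A'$.
\end{proof}

\section{Application to log canonical divisors}

\subsection{Proof of Corollary \ref{cor}}
Let $X'\to X$ be a log resolution, and replace $(X,\Delta)$ by $(X',\Delta_{X'})$. This adds an effective exceptional divisor to the pullback of $K_X+\Delta$. So it preserves $\kappa$ and $\ks$, on $X$ and on $X_\eta$, and it preserves abundance. The new pair has simple normal crossings and coefficients less than one, so it is strongly $F$-regular. Theorem \ref{main} with $D=K_X+\Delta$ and $A=K_Y$ gives the inequality for $\ks$ and case (1).

In case (2) we may assume that $\kappa(X_\eta,K_{X_\eta}+\Delta_\eta)\geq0$. On a curve, such a divisor is ample or $\QQ$-linearly trivial. On a surface, the pair has a good minimal model over the imperfect field $k(Y)$, by Tanaka \cite{Ta1}, \cite{Ta2}. So case (1) applies. \qed

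\subsection{Remarks on the proof}
The natural complete statement would be $C_{n,d}$ for all separable fibrations over non-uniruled bases. We fall short of it in two respects.

First, abundance is used in Lemma \ref{ab} to turn pseudo-effectivity into effectivity, and we do not know how to avoid it. The inequality for $\ks$ is free of this hypothesis.

Second, suppose that $X$ is smooth, $f$ is separable, $K_{X_\eta}$ is pseudo-effective, and $Y$ is non-uniruled but not of general type. Theorem \ref{pos} and \eqref{mono} still give
$$\ks(X,K_X)\geq\ks(Y,K_Y),$$
but our argument does not add the contribution of the fiber in this case.

Separability is used only to find a non-zero Jacobian $J(a_0,\dots,a_r)$. We do not know whether $c$ can be taken positive in Theorem \ref{pos} for inseparable fibrations.

\end{document}
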